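# Large energies in the Fermi–Pasta–Ulam–Tsingou chain with momentum exchange: the Eulerian hydrodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a ring of $n$ anharmonic oscillators whose Hamiltonian motion is perturbed by random exchanges of neighbouring momenta. We prove that under hyperbolic scaling the densities of length, momentum and energy follow the Euler system
$$\partial_t v=\partial_x u,\qquad \partial_t u=\partial_x\tau,\qquad \partial_tE=\partial_x(u\tau)$$
as long as its solution is smooth. The potential may be any polynomial of positive even degree with positive leading coefficient, convex or not. Earlier derivations required at most quadratic growth, and so excluded the quartic Fermi–Pasta–Ulam–Tsingou chain. For a fixed exchange rate and a local Gibbs initial state, the relative entropy is $O(n^{1/2+\epsilon})$ for every $\epsilon>0$. The limit also holds if the rate vanishes like a small power of $n$.

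The obstacle is that the energy current has no exponential moment. Following an idea of Tóth and Valkó, we choose a cutoff for which the discarded current is, up to manageable terms, a time derivative. Their cutoff comes from a Lax entropy. Ours comes from a nonlocal functional, the workload of a queue fed by the energy profile.

## 1 Introduction

### 1.1 The PDE and what is known about its derivation

The object of this paper is the Euler system in Lagrangian coordinates,
$$\partial_t v=\partial_x u,\qquad \partial_t u=\partial_x\tau,\qquad \partial_tE=\partial_x(u\tau).\tag{1.1}$$
Here $v$, $u$, $E$ are the length, momentum and energy per particle, and $\tau=\tau(v,E-u^2/2)$ is the equilibrium tension. The system should describe the large scale motion of the chain
$$\dot r_j=p_j-p_{j-1},\qquad \dot p_j=V'(r_{j+1})-V'(r_j).\tag{1.2}$$
The classical example is the Fermi–Pasta–Ulam–Tsingou (FPUT) potential $V(r)=c_2r^2+c_3r^3+c_4r^4$ with $c_4>0$.

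The ergodicity needed to pass from (1.2) to (1.1) is not known, so one adds a noise which respects the three conservation laws. The standard choice, due to Fritz, Funaki and Lebowitz [4], exchanges neighbouring momenta at random times. The closest earlier results all use Yau's relative entropy method [13]:

— Olla, Varadhan and Yau [9] derived the Euler equations for a gas with weak conservative noise. They modified the kinetic energy so that the energy current is dominated by the energy.

— Braxmeier-Even and Olla [3] derived (1.1) for the chain with momentum exchange, including a boundary tension. They obtain relative entropy $o(n)$ for potentials growing at most quadratically. They list domination of the currents by the energy among the requirements of the method. See also the survey [1].

— Bernardin and Stoltz [2] treated a related chain with two conservation laws, assuming among other things that $V''$ is bounded.

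— Xu [11] and Xu and Zhao [12] obtained quantitative entropy bounds for chains whose noise does not conserve energy.

The growth restriction has a simple source. The energy current is $-p_jV'(r_{j+1})$. If $V$ grows like $|r|^q$ with $q>2$, then under every Gibbs measure
$$\mathbf E\exp\{\epsilon\, p_jV'(r_{j+1})\}=\infty\qquad\text{for all }\epsilon\neq0 .\tag{1.3}$$
Hence the entropy inequality does not control the current carried by a few very energetic particles.

Our goal is to derive (1.1) for every $q\ge2$, without changing the kinetic energy or the noise. To our knowledge the case $q>2$ was open.

We start from an idea of Tóth and Valkó [10], who met a divergence like (1.3) in a low density limit of two-component lattice gases. They took the cutoff function to be a derivative of a Lax entropy. The current removed by the cutoff then arises when the generator acts on a function of block averages. It therefore cancels in time, and the errors are paid for by entropy production.

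Their construction uses the abundance of Lax entropies of two-by-two systems, which is not available for (1.1). The following heuristic describes our substitute. Suppose that $\partial_te=\partial_xJ$, fix a high level $M$, and put
$$Q(x)=\sup_{y\le x}\int_y^x(e-M)\,dz .$$
This is Loynes' formula [8] for the workload of a queue. The set $\{Q>0\}$ contains $\{e>M\}$, and it is small by the maximal inequality. On this set the supremum is attained at a point $y_*$ with $e(y_*)=M$, and
$$J(x)=\partial_tQ(x)+J(y_*).$$
So *the current at a point of high energy is a time derivative plus the current at a point of moderate energy*. Section 5 builds a smooth microscopic version of $Q$.

The errors in this cancellation are affordable only while the total excess energy is not much larger than $n^{1/2}$. The rest of the proof must therefore be quantitative, and for this we borrow three further devices. Products of local variables are replaced by products of block averages as in Jara and Menezes [7]. The local Gibbs density is corrected as in Funaki, Uchiyama and Yau [5]; our corrector for the pressure is a quantitative form of the argument of [4]. Finally, we differentiate an $L^p$ norm with a moving exponent, as in Gross [6].

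### 1.2 The structure of the paper

Section 2 defines the model and Section 3 states the result. Section 4 reduces it to an inequality at fixed time. Section 5 introduces the cutoff and splits that inequality into two propositions. Section 6 lists the probabilistic tools. Large energies are treated in Section 7 and moderate energies in Section 8. The lemmas of Sections 5 and 6 are proved in Sections 9 and 10. The Appendix solves an ordinary differential equation needed in Section 8.

## 2 The microscopic model

### 2.1 State space, conserved quantities

Let $\mathbb T=\mathbb R/\mathbb Z$ and $\mathbb T^n=\mathbb Z/n\mathbb Z$. A configuration is $\omega=(r_j,p_j)_{j\in\mathbb T^n}\in\mathbb R^{2n}$. Sequences on $\mathbb T^n$ are extended periodically to $\mathbb Z$. A sum with no stated range runs over $\mathbb T^n$.

Our only condition on the potential is the following.

**(A)** $V\in C^2(\mathbb R)$, and there are $q\ge2$ and $c,C>0$ such that, for all large $|r|$,
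$$rV'(r)\ge c|r|^q,\qquad |V''(r)|\le C|r|^{q-2}.$$

Adding a constant, we arrange that $V\ge1$. With $\kappa:=1/q$, condition (A) gives
$$|V'(r)|\le CV(r)^{1-\kappa},\qquad 1+|r|\le CV(r)^{\kappa}.\tag{2.1}$$
We write $F_j=V'(r_j)$ and $e_j=p_j^2/2+V(r_j)$. The locally conserved quantities are $\zeta_j=(r_j,p_j,e_j)$.

### 2.2 Infinitesimal generator, fluxes

Let $\omega^k$ be $\omega$ with $p_k$ and $p_{k+1}$ interchanged, and put $\nabla_kf(\omega)=f(\omega^k)-f(\omega)$. Define
$$A=\sum_j\big\{(p_j-p_{j-1})\partial_{r_j}+(F_{j+1}-F_j)\partial_{p_j}\big\},\qquad S=\sum_k\nabla_k .$$
The process has generator $n(A+\gamma S)$, where $\gamma=\gamma(n)>0$ is the exchange rate. Its law at time $t$ is $\mu^n_t$. The energy surfaces are compact and invariant, so the process exists for all times. It preserves Lebesgue measure. The fluxes are given by
$$A\zeta_j=J_j-J_{j-1},\qquad J_j=(p_j,\;F_{j+1},\;p_jF_{j+1}).\tag{2.2}$$

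### 2.3 Stationary measures, expectations

For $\tau,u\in\mathbb R$ and $\beta>0$, let $\pi_{\tau,u,\beta}$ be the probability measure on $\mathbb R^2$ with density proportional to
$$\exp\big\{-\beta\big(V(r)-\tau r+(p-u)^2/2\big)\big\}.$$
Its product powers are stationary. With $\langle\cdot\rangle$ denoting expectation, put
$$v=\langle r\rangle,\qquad E=\langle e\rangle=\langle V\rangle+\frac1{2\beta}+\frac{u^2}2 .$$
Since $1,r,p,e$ are linearly independent, $(\tau,u,\beta)\mapsto(v,u,E)$ is a diffeomorphism onto an open set. This defines the tension in (1.1). Integration by parts gives
$$\beta\langle(V'-\tau)y\rangle=\langle y'\rangle\tag{2.3}$$
whenever $y(r)$ and $y'(r)$ grow at most polynomially. In particular $\langle V'\rangle=\tau$.

## 3 The main result

By a *smooth solution* we mean a $C^2$ map $(\tau,u,\beta):[0,T]\times\mathbb T\to\mathbb R^2\times(0,\infty)$ for which $(v,u,E)$ solves (1.1). Its local equilibrium measure is
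$$\nu^n_t=\prod_j\pi_{(\tau,u,\beta)(t,j/n)} .$$
Relative entropy is denoted by $H(\cdot\,|\,\cdot)$.

**Theorem 1.** *Assume (A), fix $0<\delta\le1/(100q)$, and let*
$$n^{-\delta}\le\gamma(n)\le n^{1/3}.$$
*Let a smooth solution of (1.1) on $[0,T]$ be given. If*
$$\mu^n_0\le\exp\{n^{1/2+\delta}\}\,\nu^n_0,\tag{3.1}$$
*then for all large $n$*
$$\sup_{t\le T}H(\mu^n_t\,|\,\nu^n_t)\le n^{1/2+2\delta}.\tag{3.2}$$

**Remarks.**

(i) If $\gamma$ is constant and $\mu_0^n=\nu_0^n$, then $\delta$ may be taken arbitrarily small.

(ii) Neither $T$ nor the solution is assumed to be small.

(iii) The proof uses polynomial growth through $\kappa>0$. It does not cover the Toda potential, boundary forces, or all initial laws of relative entropy $o(n)$.

**Corollary 1.** *Let $\phi:\mathbb T\to\mathbb R$ be continuous.*

*(i) Under the conditions of Theorem 1, for all large $n$ and all $t\le T$,*
$$\mu^n_t\Big(\Big|\frac1n\sum_j\phi(j/n)\big\{\zeta_j-(v,u,E)(t,j/n)\big\}\Big|>n^{-1/4+\delta}\Big)\le\exp\{-n^{1/2+\delta}\}.$$

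*(ii) If (3.1) is replaced by $H(\mu^n_0|\nu^n_0)=o(n^{1/2+\delta})$, this probability still tends to zero, uniformly in $t\le T$.*

## 4 Notation and preparatory computations

From now on $n$ is large and is dropped as a superscript. Positive constants $c,C$ may depend on $V$, $\delta$, $T$ and the solution. They do not depend on $n$, $t$, the site or the configuration. The Lebesgue density of $\nu_t$ is $\varrho_t$, and $\langle\cdot\rangle$ also denotes expectation under $\nu_t$.

### 4.1 Scales and blocks

Put
$$m=\lfloor n^{2/5}\rfloor,\quad l=\lfloor n^{1/2-\delta}\rfloor,\quad K=n^{1/2+2\delta},\quad \Lambda=(\log n)^{3/4},\quad\theta=(m/K)^{\kappa/2}.$$
Since $\delta\le\kappa/100$, we have $\theta K^2\le n^{1-\delta-\kappa\delta}$, and
$$l^2\Lambda^8\le n\gamma,\qquad \theta K^2\Lambda^2\le n\gamma,\qquad K^{3/2}\le m^2,\qquad\gamma K\le n .\tag{4.1}$$
Moreover $\exp\{C\Lambda\}=n^{o(1)}$, while $\exp\{-c\Lambda^2\}$ decays faster than any power of $n$.

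For $s\in\{m,l\}$, let $a_s$ be the probability distribution on $\mathbb Z$ proportional to $\exp\{-|i|/s\}$. The block averages of a sequence $y$ are
$$y^{(s)}_j=\sum_{i\in\mathbb Z}a_s(i)\,y_{j+i},\qquad \hat y_j=y_j^{(m)} .$$
We abbreviate $a=a_m$. These weights make the block energy vary slowly:
$$1\le e^{(s)}_j\le3e_k^{(s)}\qquad\text{if }|j-k|\le s.\tag{4.2}$$

Fix $c_0>0$ and $M\ge1$ such that, for all $t$ and $j$,
$$\log\langle\exp\{c_0e_j\}\rangle\le c_0M/2-1.\tag{4.3}$$
Partition $\mathbb T^n$ into arcs $B$ with $m/2\le|B|\le m$. The *excess energy* is
$$X=\sum_BX_B+\sum_j(e_j-\Lambda^2)_+,\qquad X_B=\Big(\sum_{j\in B}(e_j-M)\Big)_+ .$$
Clearly
$$\sum_je_j\mathbf 1\{e_j>2\Lambda^2\}\le2X.\tag{4.4}$$
We work on the invariant set $\Omega_0$ and its good part $\mathcal G$:
$$\Omega_0=\Big\{\sum_je_j\le Mn\Big\},\qquad\mathcal G=\Omega_0\cap\{X\le2K\}.$$
On $\mathcal G$ we have $\max_je_j\le3K$.

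### 4.2 Tame terms

An auxiliary process will be killed at the rate
$$\Theta=\exp\{\sqrt n\}\,\min\{1,(X-K)_+\}.$$
For a probability density $\psi$ with respect to Lebesgue measure, supported in $\Omega_0$, put
$$D(\psi)=\sum_k\int\big(\nabla_k\sqrt\psi\big)^2d\omega,$$
$$\mathcal R(t,\psi)=H(\psi\,d\omega\,|\,\nu_t)+\frac nl+\Lambda^{-2}\big(n\gamma D(\psi)+\mathbf E_\psi\Theta\big).$$
Call $Y=Y^n(t,\omega)$ *tame* if
$$|\mathbf E_\psi Y(t,\cdot)|\le C\,\mathcal R(t,\psi)$$
for all such $\psi$ and all $t\le T$.

If $|Y|\le\exp\{Cl\}$ on $\Omega_0$, then $|Y|\le\Lambda^{-2}\Theta$ on $\Omega_0\setminus\mathcal G$. Every function whose tameness we check is bounded on $\Omega_0$ by a power of $n$, except the last term of (4.6) below, which is bounded by $\exp\{Cl\}$. Thus *pointwise estimates are needed only on $\mathcal G$*. Lemma 2 will show that $X$ is tame. So, for all these functions,
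$$|Y|\le C(X+n/l)\ \text{ on }\mathcal G\quad\Longrightarrow\quad Y\text{ is tame.}\tag{4.5}$$

### 4.3 Reduction to a fixed time bound

**Proposition 1.** *There is a function $G$, of class $C^1$ near $[0,T]\times\Omega_0$ and with $|G|\le Cl$ on that set, with the following property. If $U=-\log\varrho_t-G$ and*
$$\mathcal W=(\partial_t+nA)U+2n\gamma\sum_k\big(\cosh(\nabla_kU/2)-1\big),\tag{4.6}$$
*then $\Lambda^{-1}\mathcal W$ is tame.*

*Proof of Theorem 1 and Corollary 1, given Proposition 1.* Let
$$f_0=\varrho_0\min\Big\{1,\Big(2-\frac2{Mn}\sum_je_j\Big)_+\Big\}.$$
Let $f_t$ be the sub-probability density of the process started from $f_0$ and killed at rate $\Theta$. It is supported in $\Omega_0$ and solves
$$\partial_tf=-nAf+n\gamma Sf-\Theta f .$$
Expansion in the number of exchanges shows that $f$ is Lipschitz in $\omega$. By the equation it is also Lipschitz in $t$. This justifies the differentiations below, for almost every $t$.

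Choose $C_0>0$ with $\mathbf E_\psi\mathcal W\le C_0\Lambda\mathcal R$, and put
$$\varepsilon(t)=\exp\{-2C_0\Lambda t\},\qquad\alpha=\frac{\varepsilon}{1+\varepsilon},$$
$$N(t)=\int f_t^{1+\varepsilon}\exp\{\varepsilon U\}\,d\omega,\qquad\psi=N^{-1}f_t^{1+\varepsilon}\exp\{\varepsilon U\}.$$
Write $\psi^k(\omega)=\psi(\omega^k)$. Integrating by parts in the term with $A$, and substituting $\omega\to\omega^k$ in the term with $S$, we get
$$\begin{aligned}(\log N)'={}&\varepsilon'\,\mathbf E_\psi(\log f+U)+\varepsilon\,\mathbf E_\psi(\partial_t+nA)U-(1+\varepsilon)\mathbf E_\psi\Theta\\&+(1+\varepsilon)n\gamma\sum_k\int\big(\psi^{1-\alpha}(\psi^k)^\alpha\exp\{\alpha\nabla_kU\}-\psi\big)d\omega .\end{aligned}$$
Since $\alpha\le1/2$, the inequality of arithmetic and geometric means gives
$$\psi^{1-\alpha}(\psi^k)^\alpha\exp\{\alpha\nabla_kU\}\le(1-2\alpha)\psi+2\alpha\sqrt{\psi\psi^k}\,\exp\{\nabla_kU/2\}.$$
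Under the integral, symmetry lets us replace the last exponential by $\cosh(\nabla_kU/2)$. Using $\sqrt{\psi\psi^k}\le(\psi+\psi^k)/2$, we see that the exchange term is at most
$$\varepsilon n\gamma\Big(-D(\psi)+2\,\mathbf E_\psi\sum_k\big(\cosh(\nabla_kU/2)-1\big)\Big).$$
Write $H=H(\psi\,d\omega|\nu_t)$. As $C_0\le\Lambda$, Proposition 1 yields
$$(\log N)'\le\varepsilon'\,\mathbf E_\psi(\log f+U)+\varepsilon C_0\Lambda(H+n/l).$$
By the definition of $\psi$,
$$(1+\varepsilon)\mathbf E_\psi(\log f+U)=H-\mathbf E_\psi G+\log N .$$
Therefore
$$\Big(\frac{\log N}{1+\varepsilon}\Big)'\le\frac{\varepsilon'(H-\mathbf E_\psi G)}{(1+\varepsilon)^2}+\frac{\varepsilon C_0\Lambda(H+n/l)}{1+\varepsilon}\le C\Lambda\varepsilon\,\frac nl ,$$
because the total coefficient of $H$ is nonpositive. Since $N(0)\le\exp\{Cl\}$ and $\int_0^T\Lambda\varepsilon\,dt\le C$, we obtain
$$\int(f_t/\varrho_t)^{1+\varepsilon}d\nu_t\le\exp\{Cn/l\}.$$
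On $[0,T]$ we have $\alpha\ge n^{-\delta/4}$. By Hölder's inequality, every event $\mathcal E$ satisfies
$$\int_{\mathcal E}f_t\,d\omega\le\exp\{Cn/l\}\;\nu_t(\mathcal E)^{n^{-\delta/4}}.\tag{4.7}$$

Next we remove the killing. By (4.3), $1-\int f_0\le\exp\{-n\}$. By Lemma 2(i), $\nu_t(X>K)\le2\exp\{-c_0K/2\}$. So (4.7) gives
$$1-\int f_t\,d\omega\le\exp\{-n\}+\int_0^T\!\!\int\Theta f_s\,d\omega\,ds\le\exp\{-n^{1/2+3\delta/2}\}.$$
The law of the process started from $\nu_0$ dominates $f_t\,d\omega$. Hence, by (3.1),
$$\mu_t(\mathcal E)\le\exp\{n^{1/2+\delta}\}\Big(\int_{\mathcal E}f_t\,d\omega+1-\int f_t\,d\omega\Big).$$
We conclude that for each fixed $c>0$ and all large $n$,
$$\nu_t(\mathcal E)\le\exp\{-cK\}\quad\Longrightarrow\quad\mu_t(\mathcal E)\le\exp\{-4n^{1/2+\delta}\}.\tag{4.8}$$

Bernstein's inequality and (4.8) give Corollary 1(i). For part (ii), restrict $\mu_0$ to the set where $d\mu_0/d\nu_0\le\exp\{n^{1/2+\delta}\}$. The proof of (4.8) applies to this restriction. The discarded mass is at most $(H(\mu_0|\nu_0)+1)\,n^{-1/2-\delta}$.

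For (3.2), take $\mathcal E=\{\log(d\mu_t/d\nu_t)>K/2\}$, so that $\nu_t(\mathcal E)\le\exp\{-K/2\}$. Invariance of Lebesgue measure bounds the density of $\mu_t$ by $\exp\{Cn\}$. Thus $\log(d\mu_t/d\nu_t)\le C\sum_je_j$. By conservation of energy and (3.1),
$$\mathbf E_{\mu_t}\Big(\sum_je_j\Big)^2\le Cn^2\exp\{n^{1/2+\delta}\}.$$
The Cauchy–Schwarz inequality and (4.8) now give $H(\mu_t|\nu_t)\le K/2+o(1)$. ∎

### 4.4 The terms to be estimated

Put
$$\tilde p_j=p_j-u(t,j/n),\qquad\tilde F_j=F_j-\tau(t,j/n),\qquad b_j=-\partial_x\beta(t,j/n).$$
In the $j$-th term of a sum, macroscopic functions are evaluated at $(t,j/n)$.

On $\Omega_0$ we have $\sum_j|J_j|\le Cn^{3/2}$. So (2.2) and summation by parts give
$$-nA\log\varrho_t=\sum_j\partial_x(\beta\tau,\beta u,-\beta)\cdot J_j+O(\sqrt n).$$
Expand around $p=u$, $F=\tau$. The constant term is $\partial_x(\beta u\tau)$, whose sum over $j$ is $O(1)$. Hence
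$$-nA\log\varrho_t=\sum_j\big\{b_j\tilde p_j\tilde F_{j+1}+\beta(\partial_x\tau)\tilde p_j+\beta(\partial_xu)\tilde F_j\big\}+O(\sqrt n).$$
The term of $-\partial_t\log\varrho_t$ which is linear in $\tilde p_j$ is $-\beta(\partial_tu)\tilde p_j$. By (1.1) it cancels the second term above. We are left with
$$-(\partial_t+nA)\log\varrho_t=\sum_jb_j\tilde p_j\tilde F_{j+1}+\sum_jW_j+O(\sqrt n),\tag{4.9}$$
where
$$W_j=g(t,j/n,r_j)+\tfrac12(\partial_t\beta)(\tilde p_j^2-\beta^{-1}),$$
$$g=\beta(\partial_xu)(V'-\tau)-\partial_t(\beta\tau)\,(r-v)+(\partial_t\beta)(V-\langle V\rangle).$$

The last two terms of $g$ add up to minus the time derivative of the logarithm of the density of $r$. So (2.3) gives $\langle gy\rangle=\langle y'\rangle\partial_xu-\partial_t\langle y\rangle$ for $y=y(r)$. The equations (1.1) imply $\partial_t(\langle V\rangle+1/(2\beta))=\tau\partial_xu$. Therefore
$$\langle g\rangle=0,\qquad\langle gr\rangle=0,\qquad\langle gV\rangle=-\frac{\partial_t\beta}{2\beta^2}.\tag{4.10}$$

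## 5 Cutoff

### 5.1 Where the direct approach breaks down

Split the force as $F_j=F^\le_j+F^>_j$, where
$$F_j^>=F_j\,\mathbf 1\{V(r_j)>2\Lambda^2\}.$$
By (2.1) and (4.4),
$$|F_j^\le|\le C\Lambda e_j^{1/2},\qquad\sum_j|F^>_j|\le CX.\tag{5.1}$$
The current $p_jF^\le_{j+1}$ is dominated by $\Lambda$ times the energy, and Proposition 1 allows the loss of a factor $\Lambda$. The difficult part of (4.9) is
$$\mathcal T=\sum_jb_j\,p_jF^>_{j+1}.$$
Its terms have the divergence (1.3). Using the noise to replace $p_j$ by a block average does not suffice, since a whole block may be both strongly stressed and fast. We cancel the current of such blocks by a term $nAG_1$.

### 5.2 The cutoff function

For integers $i\le j$ define
$$I(i,j)=\frac1m\sum_{i<k\le j}(\hat e_k-3M-2),$$
$$Q_j=\log\Big(\frac1m\sum_{i\le j}\exp I(i,j)\Big),\qquad\Pi_j(i)=\frac1m\exp\{I(i,j)-Q_j\}.$$
If $\sum_ke_k<2Mn$, then $I(i,j)\le(2Mn-(j-i))/m$. So on this set $Q_j$ is a smooth function of the energies, and $Q_j\le Cn/m$. It is a smoothed workload. The probability distribution $\Pi_j$ on $\{i\le j\}$ plays the role of the point $y_*$ of the Introduction.

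Fix a smooth function $\Gamma$ with $0\le\Gamma'\le1$, $\Gamma=0$ on $(-\infty,1]$, and $\Gamma'=1$ on $[2,\infty)$. Our cutoff function is $\Gamma'(Q_j)$. Put
$$G_0=\frac mn\sum_jb_j\Gamma(Q_j),\qquad w_i=b_i\Gamma'(Q_i)-\sum_{j\in\mathbb Z,\ j\ge i}b_j\Gamma'(Q_j)\Pi_j(i).$$
Suppose the energies move with velocities $\dot e_k=y_k-y_{k-1}$, where $y$ is periodic, while $t$ is held fixed. Then $\dot I(i,j)=(\hat y_j-\hat y_i)/m$, and so
$$n\dot G_0=\sum_jb_j\Gamma'(Q_j)\Big(\hat y_j-\sum_{i\le j}\Pi_j(i)\hat y_i\Big)=\sum_iw_i\hat y_i .\tag{5.2}$$
By (2.2), this gives $nAG_0$ when $y_k=p_kF_{k+1}$.

Define also
$$\mathcal C=\{j\in\mathbb T^n:Q_j>1/2\},\qquad\bar w_i=\mathbf 1_{\mathcal C}(i)+\sum_{j\in\mathbb Z,\ j\ge i}\mathbf 1_{\mathcal C}(j)\Pi_j(i).$$
Then $|w_i|\le C\bar w_i$.

**Lemma 1.** *On $\mathcal G$ the following hold.*

*(i) $|\mathcal C|\le3X$, $\ \sum_{j\in\mathcal C}\hat e_j\le CX$, and $|G_0|+|\partial_tG_0|\le CX^2/n$.*

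*(ii) If $\Gamma'(Q_j)\ne1$, then $\hat e_j\le C$.*

*(iii) $\sum_{i\le j}\Pi_j(i)\hat e_i^2\le C$ for every $j$, and $\sum_i\bar w_i\hat e_i\le CX$.*

*(iv) $|\nabla_kw_i|\le Cm^{-2}(e_k+e_{k+1})\bar w_i$, and $\sum_k|\nabla_kG_0|\le CX/n$.*

The proof is in Section 9.

For $R\ge1$, fix a smooth bounded function $h_R$ with $|h_R'|\le1$ and $h_R(s)=s$ for $|s|\le R$. Set
$$G_1=l\,h_1(G_0/l).$$
Then $|G_1|\le Cl$ and $|\nabla_kG_1|\le|\nabla_kG_0|$. Since $K^2/n=o(l)$, we have $G_1=G_0$ in a neighbourhood of $\mathcal G$.

### 5.3 Outline of the remaining steps

Sections 7 and 8 prove the following two statements.

**Proposition 2** (Large energies). *$\Lambda^{-1}(\mathcal T-nAG_1)$ is tame.*

**Proposition 3** (Moderate energies).

*(i) $\Lambda^{-1}\big(\sum_jb_j\tilde p_j\tilde F_{j+1}-\mathcal T\big)$ is tame.*

*(ii) There is a $C^1$ function $G_2$ such that $\sum_jW_j-nAG_2$ is tame and, on $\Omega_0$,*
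$$|G_2|+|\partial_tG_2|\le Cl,\qquad\sum_k(\nabla_kG_2)^2\le Cn^{-2}\sum_je_j^2.\tag{5.3}$$

*Proof of Proposition 1, given these.* Take $G=G_1+G_2$. By (4.9), (4.5), Lemma 1(i) and the two propositions, $\Lambda^{-1}(\partial_t+nA)U$ is tame.

For the other term, note that $|\nabla_k\log\varrho_t|\le C(e_k+e_{k+1})/n$. By (4.4), $\sum_je_j^2\le2\Lambda^2Mn+4X^2$ on $\Omega_0$. Together with Lemma 1(iv) and (5.3), this gives on $\mathcal G$
$$\sum_k(\nabla_kU)^2\le Cn^{-2}(\Lambda^2n+KX)=o(1).$$
So on $\mathcal G$ the last term of (4.6) is at most $C\gamma\Lambda^2+C\gamma KX/n\le C(n/l+X)$. It is tame by (4.5). ∎

## 6 Tools

We use three classical facts.

* *Entropy inequality.* $\mathbf E_\mu Y\le H(\mu|\nu)+\log\mathbf E_\nu\exp Y$.
* *Bernstein's inequality.* If $y_1,\dots,y_N$ are independent and centred, with $\mathbf E\exp\{|y_i|/C\}\le C$, then $\mathbf P(|y_1+\dots+y_N|>Ns)\le2\exp\{-cNs^2\}$ for $0\le s\le1$, where $c=c(C)$.
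* *Maximal ergodic inequality.* If $d\ge0$ is $n$-periodic, then at most $\sum_kd_k$ sites $j\in\mathbb T^n$ admit an integer $i<j$ with $\sum_{i<k\le j}d_k>j-i$.

The four lemmas below are proved in Section 10.

### 6.1 Estimates by entropy

**Lemma 2** (Energy bounds).

*(i) $\langle\exp\{c_0X/2\}\rangle\le2$. In particular $X$ is tame.*

*(ii) $\sum_j(e_j^{(s)}-3M)_+\le3X$ for $s\in\{m,l\}$.*

*(iii) The set $\mathcal B=\{j:e_j^{(l)}>12M\}$ satisfies $\sum_{j\in\mathcal B}(e_j+e_{j+1}+e_j^{(l)})\le CX$.*

*(iv) For each $c>0$, on $\mathcal G$ and for every $j$, $\ \sum_{k\in\mathbb Z}e_k\exp\{-c|k-j|/m\}\le C_cK$.*

Let $0\le\alpha\le1$. We call $(\xi_j)$ a *centred family of order $\alpha$* if $\xi_j$ depends only on $t$ and the sites $j-1,j,j+1$, and
$$\langle\xi_j\rangle=0,\qquad|\xi_j|\le C(e_{j-1}+e_j+e_{j+1})^\alpha .$$
An *$l$-average* of it is a family $\bar\xi_j=l^{-1}\sum_{|i|\le2l}c_i\xi_{j+i}$ with numbers $|c_i|\le1$. By Jensen's inequality,
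$$|\bar\xi_j|\le C\big(e_j^{(l)}\big)^\alpha.\tag{6.1}$$

**Lemma 3** (Fluctuation bounds). *Let $\bar\xi$ and $\bar\eta$ be $l$-averages of centred families of orders $\alpha$ and $1-\alpha$. Then $\sum_j\min\{\bar\xi_j^2,1\}$ and $\sum_j|\bar\xi_j\bar\eta_j|$ are tame.*

### 6.2 Estimates by entropy production

**Lemma 4** (Exchange bound). *Let the functions $Z_k$ be polynomially bounded on $\Omega_0$ and satisfy $Z_k(\omega^k)=-Z_k(\omega)$. Suppose that*
$$\sum_kZ_k^2\le n\gamma\Lambda^{-2}\,Y\quad\text{on }\mathcal G,$$
*where $Y\ge0$ is tame. Then $\sum_kZ_k$ is tame.*

**Lemma 5** (Block replacement). *Let $d\in\{1,2\}$. Let $(\xi_j)$ be a centred family of order $1-d/2$ in which $\xi_j$ depends only on $t,p_{j-1},r_j,r_{j+1}$. Then $\sum_j\xi_j(p_j^d-\langle p_j^d\rangle)$ is tame.*

The following weights, taken from [7], are used in Sections 8 and 10. Let $\lambda_i$ be the probability that the sum of two independent uniform variables on $\{0,\dots,l-1\}$ equals $i$. For $i\ge0$ put $\sigma_i=\sum_{i'>i}\lambda_{i'}$. Then $\lambda_i\le1/l$ and $0\le\sigma_i\le1$, and both vanish for $i>2l-2$. For periodic sequences $y$ and $z$,
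$$\sum_{i\ge0}\sigma_i(y_{j+i+1}-y_{j+i})=\sum_{i\ge0}\lambda_iy_{j+i}-y_j,\tag{6.2}$$
$$\sum_jz_j\sum_{i\ge0}\lambda_iy_{j+i}=\sum_j\Big(\frac1l\sum_{i=0}^{l-1}z_{j-i}\Big)\Big(\frac1l\sum_{i=0}^{l-1}y_{j+i}\Big).\tag{6.3}$$

## 7 Control of the large energies: proof of Proposition 2

### 7.1 Preparations

All estimates in this section are on $\mathcal G$. Write
$$y_k=F_{k+1},\qquad y_k^>=F^>_{k+1},\qquad y^\le_k=F^\le_{k+1}.$$
For $z=y$ or $z=y^>$, consider the block covariance $C_i[z]=\widehat{(pz)}_i-\hat p_i\hat z_i$. It equals
$$\sum_{j'<j}a(j-i)a(j'-i)(z_j-z_{j'})(p_j-p_{j'}),$$
where $j,j'\in\mathbb Z$. Telescoping the last factor gives
$$C_i[z]=\sum_{k\in\mathbb Z}\Phi_{i,k}[z]\,(p_{k+1}-p_k),\qquad\Phi_{i,k}[z]=\sum_{j'\le k<j}a(j-i)a(j'-i)(z_j-z_{j'}).\tag{7.1}$$
The coefficients $\Phi_{i,k}[z]$ do not depend on the momenta.

We have $|b_j-\hat b_j|\le Cm/n$ and $|p_j|\le CK^{1/2}$, and $mK^{1/2}\le n$. So (5.1) gives
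$$\mathcal T=\sum_ib_i\widehat{(py^>)}_i+O(X).$$
By (5.2), it follows that
$$\mathcal T-nAG_1=\sum_i\big(b_i\hat p_i\hat y^>_i-w_i\hat p_i\hat y_i\big)+\sum_ib_iC_i[y^>]-\sum_iw_iC_i[y]+O(X).\tag{7.2}$$

### 7.2 The cancellation

By the definition of $w$, the first sum in (7.2) equals
$$\sum_jb_j\big(1-\Gamma'(Q_j)\big)\hat p_j\hat y_j^>\;-\;\sum_jb_j\Gamma'(Q_j)\hat p_j\hat y_j^\le\;+\;\sum_jb_j\Gamma'(Q_j)\sum_{i\le j}\Pi_j(i)\hat p_i\hat y_i .$$
The term $b_j\Gamma'(Q_j)\hat p_j\hat y_j^>$, in which both factors may be large, has cancelled. We bound the three that remain.

In the first, $|\hat p_j|\le(2\hat e_j)^{1/2}\le C$ by Lemma 1(ii). So it is $O(X)$ by (5.1).

In the second, $|\hat p_j\hat y_j^\le|\le C\Lambda\hat e_j$, and only $j\in\mathcal C$ contribute. So it is $O(\Lambda X)$ by Lemma 1(i).

In the third, $|\hat p_i\hat y_i|\le C\hat e_i^2$. So it is $O(|\mathcal C|)=O(X)$ by Lemma 1(i) and (iii).

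### 7.3 The covariance with deterministic weights

By (7.1) and periodicity, $\sum_ib_iC_i[y^>]=\sum_kZ_k$, where
$$Z_k=(p_{k+1}-p_k)\Psi_k^>,\qquad\Psi^>_k=\sum_{i\in\mathbb Z}b_i\Phi_{i,k}[y^>].$$
The function $Z_k$ changes sign under the $k$-th exchange. Since
$$\sum_{i\in\mathbb Z}a(j-i)a(j'-i)\le Cm^{-1}\exp\{-|j-j'|/(2m)\},$$
we have
$$|\Psi_k^>|\le C\sum_{j\in\mathbb Z}|y_j^>|\exp\{-|j-k|/(2m)\}.$$
By (2.1), Hölder's inequality and Lemma 2(iv), this is at most $Cm^\kappa K^{1-\kappa}\le C\theta K$. By Lemma 2(iv) and (5.1),
$$\sum_k(e_k+e_{k+1})|\Psi_k^>|\le CK\sum_j|y_j^>|\le CKX.$$
Hence $\sum_kZ_k^2\le C\theta K^2X$. By (4.1) and Lemma 4, the second sum in (7.2) is tame.

### 7.4 The covariance with the cutoff weights

Suppose $k\ge i$. Then (7.1) gives
$$|\Phi_{i,k}[y]|\le\sum_{j>k}a(j-i)\big(|y_j|+\widehat{|y|}_i\big).$$
For $k<i$ the same bound holds with the sum taken over $j\le k$. By (2.1), (4.2) and Hölder's inequality,
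$$|\Phi_{i,k}[y]|\le C\hat e_i^{\,1-\kappa}\exp\{-\kappa|k-i|/m\}.\tag{7.3}$$
With $c=\kappa/(2-\kappa)$, Hölder's inequality and Lemma 2(iv) also give
$$\begin{aligned}\sum_{k\in\mathbb Z}e_k\exp\{-\kappa|k-i|/m\}&\le(Cm\hat e_i)^{\kappa/2}\Big(\sum_{k\in\mathbb Z}e_k\exp\{-c|k-i|/m\}\Big)^{1-\kappa/2}\\&\le C\theta K\hat e_i^{\,\kappa/2}.\end{aligned}\tag{7.4}$$
Put
$$\Psi_k=\sum_{i\in\mathbb Z}w_i\Phi_{i,k}[y],\qquad\bar\Psi_k=\sum_{i\in\mathbb Z}\bar w_i|\Phi_{i,k}[y]| .$$
From (7.3), (7.4), periodicity and Lemma 1(iii) we obtain
$$\max_k\bar\Psi_k\le CX\le CK,\qquad\sum_k(e_k+e_{k+1})\bar\Psi_k\le C\theta KX.\tag{7.5}$$

The weights $w_i$ depend on the momenta, so we symmetrize. Write
$$\sum_iw_iC_i[y]=\sum_kZ_k-\frac12\sum_k(p_{k+1}-p_k)\nabla_k\Psi_k,\tag{7.6}$$
where now
$$Z_k=\tfrac12(p_{k+1}-p_k)\big(\Psi_k(\omega)+\Psi_k(\omega^k)\big).$$
Again $Z_k$ changes sign under the $k$-th exchange. By Lemma 1(iv),
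$$|\nabla_k\Psi_k|\le Cm^{-2}(e_k+e_{k+1})\bar\Psi_k\le C\bar\Psi_k .$$
Thus (7.5) gives $\sum_kZ_k^2\le C\theta K^2X$, and $\sum_kZ_k$ is tame by (4.1) and Lemma 4. By (7.5) and (4.1), the last sum in (7.6) is bounded in absolute value by
$$CK^{1/2}m^{-2}\,\theta KX\le CX .$$

### 7.5 Summing up

The first sum in (7.2) is $O(\Lambda X)$ on $\mathcal G$, and the other two are tame. With (4.5), this proves Proposition 2. ∎

## 8 Control of the moderate energies: proof of Proposition 3

### 8.1 Proof of (i)

Since $\tilde F_j=F_j-\langle F_j\rangle$, the difference $\sum_jb_j\tilde p_j\tilde F_{j+1}-\mathcal T$ equals
$$\sum_jb_j\tilde p_j\big(F^\le_{j+1}-\langle F^\le_{j+1}\rangle\big)-\sum_jb_j\,u\,F_{j+1}^>-\sum_jb_j\tilde p_j\langle F^>_{j+1}\rangle .$$
By (5.1), $\xi_j=\Lambda^{-1}b_j(F^\le_{j+1}-\langle F^\le_{j+1}\rangle)$ is a centred family of order $1/2$. So Lemma 5 shows that the first sum, divided by $\Lambda$, is tame. The second sum is $O(X)$. The third is $o(1)$ on $\Omega_0$, because $|\langle F_j^>\rangle|\le C\exp\{-c\Lambda^2\}$. ∎

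### 8.2 Proof of (ii)

The noise does not act on the variables $r_j$. We use the Hamiltonian part of the generator to turn $W_j$ into terms covered by Section 6. The next lemma is proved in the Appendix.

**Lemma 6.** *There is a function $\varphi(t,x,r)$, of class $C^1$ in $(t,r)$, such that, with $\varphi'=\partial_r\varphi$,*
$$\beta^{-1}\varphi'-(V'-\tau)\varphi=g,\qquad\langle\varphi\rangle=0,\qquad\langle\varphi'\rangle=\tfrac12\partial_t\beta,$$
$$|\varphi|+|\partial_t\varphi|\le C(1+|r|),\qquad|\varphi'|\le C.$$

Write $\varphi_j=\varphi(t,j/n,r_j)$, and put
$$P_j=\frac1l\sum_{i\ge0}\sigma_i\tilde p_{j+1+i},\qquad\bar F_j=\sum_{i\ge0}\lambda_iF_{j+1+i}.$$
By (6.2), $lAP_j=\bar F_j-F_{j+1}$. By (6.1), we can fix $R\ge1$ so that $|P_j|\le R$ for $j\notin\mathcal B$. With $h=h_R$, define
$$G_2=\frac1n\sum_j\varphi_j\big(\tilde p_j+l\,h(P_j)\big).$$

The first bound in (5.3) follows from $|\varphi_j|+|\partial_t\varphi_j|\le Ce_j^{1/2}$. For the second, note that the $k$-th exchange changes $lP_k$ by at most $|p_{k+1}-p_k|$. For $1\le i\le2l$ it changes $lP_{k-i}$ by at most $|p_{k+1}-p_k|/l$. It leaves the other $P_j$ unchanged. Therefore
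$$n|\nabla_kG_2|\le|p_{k+1}-p_k|\Big(2|\varphi_k|+|\varphi_{k+1}|+\frac1l\sum_{i=1}^{2l}|\varphi_{k-i}|\Big).$$
Squaring, summing and using the Cauchy–Schwarz inequality gives the second bound in (5.3).

Next,
$$\begin{aligned}nAG_2=\sum_j\Big\{&\varphi_j'\,(p_j-p_{j-1})\big(\tilde p_j+l\,h(P_j)\big)+\varphi_j(\bar F_j-F_j)\\&+\varphi_j\big(h'(P_j)-1\big)(\bar F_j-F_{j+1})\Big\}.\end{aligned}$$
By Lemma 6,
$$\varphi_j'\tilde p_j^2-\varphi_j\tilde F_j=W_j+(\varphi'_j-\langle\varphi'_j\rangle)(\tilde p_j^2-\beta^{-1}).$$
The functions $u$ and $\tau$ vary by $O(l/n)$ over $2l$ sites. Hence, on $\Omega_0$,
$$\begin{aligned}nAG_2-\sum_jW_j={}&\sum_j(\varphi'_j-\langle\varphi'_j\rangle)(\tilde p_j^2-\beta^{-1})-\sum_j\varphi_j'\tilde p_{j-1}\tilde p_j\\&+\sum_j\varphi_j\sum_{i\ge0}\lambda_i\tilde F_{j+1+i}+\sum_jl\,\varphi_j'\,h(P_j)(p_j-p_{j-1})\\&+\sum_j\varphi_j\big(h'(P_j)-1\big)(\bar F_j-F_{j+1})+O(l).\end{aligned}$$
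We check that each of these five sums is tame.

The first two are tame by Lemma 5. For the first, use
$$\tilde p_j^2-\beta^{-1}=(p_j^2-\langle p_j^2\rangle)-2u\tilde p_j .$$

The third is tame by (6.3) and Lemma 3. Indeed, $(\varphi_j)$ and $(\tilde F_{j+1})$ are centred families of orders $\kappa$ and $1-\kappa$.

In the fourth, call the $j$-th term $Z_{j-1}$. It changes sign when $p_{j-1}$ and $p_j$ are exchanged, because $P_j$ involves neither of them. Since $h(s)^2\le C\min\{s^2,1\}$, (4.4) gives
$$\sum_kZ_k^2\le Cl^2\Big(\Lambda^2\sum_j\min\{P_j^2,1\}+X\Big).$$
So this sum is tame by (4.1) and Lemmas 3 and 4.

In the fifth, only $j\in\mathcal B$ contribute. By (2.1) and Young's inequality, each term is bounded by $C(e_j+e_{j+1}+e_j^{(l)})$. So the sum is $O(X)$ by Lemma 2(iii). ∎

## 9 The cutoff function: proof of Lemma 1

(i) Let $d_k=(\hat e_k-3M)_+$. By Lemma 2(ii), $\sum_kd_k\le3X\le n$. Also
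$$mI(i,j)\le\sum_{i<k\le j}d_k-2(j-i).$$
Suppose that $\sum_{i<k\le j}d_k\le j-i$ for every $i<j$. Then
$$\exp Q_j\le\frac1m\sum_{k\ge0}\exp\{-k/m\}\le1+\frac1m,$$
so $j\notin\mathcal C$. The maximal ergodic inequality therefore gives $|\mathcal C|\le3X$. Consequently
$$\sum_{j\in\mathcal C}\hat e_j\le3M|\mathcal C|+3X\le CX .$$
For all $i\le j$, periodicity gives $\sum_{i<k\le j}d_k\le3X+(j-i)$. So $Q_j\le1/2+3X/m$, and $0\le\Gamma(Q_j)\le(3X/m)\mathbf 1_{\mathcal C}(j)$. This gives the bounds on $G_0$ and $\partial_tG_0$.

(ii) Suppose $\hat e_j\ge9M+24$. By (4.2), $\hat e_k-3M-2\ge6$ for $j-m\le k\le j$. Thus $I(i,j)\ge3$ for $j-m\le i\le j-m/2$. It follows that $Q_j\ge3-\log2>2$, and so $\Gamma'(Q_j)=1$.

(iii) By (4.2), for $i\le j$,
$$\Pi_j(i-m)=\Pi_j(i)\exp I(i-m,i)\ge\Pi_j(i)\exp\{\hat e_i/3-3M-2\}.$$
Summing over $i\le j$ gives
$$\sum_{i\le j}\Pi_j(i)\exp\{\hat e_i/3\}\le\exp\{3M+2\},$$
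which implies the first claim. By periodicity and (i),
$$\sum_i\bar w_i\hat e_i=\sum_{j\in\mathcal C}\Big(\hat e_j+\sum_{i\le j}\Pi_j(i)\hat e_i\Big)\le CX.$$

(iv) The $k$-th exchange adds $y_j-y_{j-1}$ to $e_j$, where
$$y_j=\tfrac12(p_{k+1}^2-p_k^2)\,\mathbf 1\{j\equiv k\bmod n\}.$$
Join the two energy vectors by a straight segment. Along it every $I(i,j)$ changes by at most
$$\frac2m\max_i|\hat y_i|\le\eta:=Cm^{-2}(e_k+e_{k+1}).$$
On $\mathcal G$ we have $\eta\le CK/m^2=o(1)$. So $Q_j$ changes by at most $\eta$, and $\log\Pi_j(i)$ by at most $2\eta$.

In particular, $\Gamma'(Q_j)$ stays zero along the segment when $j\notin\mathcal C$. Hence $w_i$ changes by at most $C\eta\bar w_i$, where $\mathcal C$ and $\bar w_i$ are evaluated at the starting point. This proves the first claim.

Integrating (5.2) along the segment gives
$$n|\nabla_kG_0|\le C(e_k+e_{k+1})\sum_{i\in\mathbb Z}\bar w_i\,a(k-i).$$
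The sum of the right side over $k\in\mathbb T^n$ is at most $C\sum_i\bar w_i\hat e_i\le CX$. ∎

## 10 Proof of the tools

### 10.1 Proof of the energy bounds (Lemma 2)

(i) By (4.3),
$$\langle\exp\{c_0X_B\}\rangle\le1+\exp\{-|B|\},\qquad\langle\exp\{c_0(e_j-\Lambda^2)_+\}\rangle\le1+C\exp\{-c_0\Lambda^2\}.$$
By independence, each of the two sums defining $X$ has exponential moment $1+o(1)$ at the parameter $c_0$. The Cauchy–Schwarz inequality gives the stated bound. The entropy inequality then shows that $X$ is tame.

(ii) On each arc $B$, lifted to $\mathbb Z$, the function $a_s(\cdot-j)$ is at most three times its mean over $B$. Summing over all lifted arcs,
$$e_j^{(s)}\le3M+3\sum_B\frac{X_B}{|B|}\sum_{k\in B}a_s(k-j).$$
The sum of the last term over $j\in\mathbb T^n$ is at most $3X$.

(iii) Let $\mathcal U$ be the union of the arcs which contain $j$ or $j+1$ for some $j\in\mathcal B$. By (4.2), $e_k^{(l)}>4M$ on $\mathcal U$. So (ii) gives $M|\mathcal U|\le3X$. Consequently
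$$\sum_{k\in\mathcal U}e_k\le M|\mathcal U|+X\le4X,\qquad\sum_{k\in\mathcal U}e_k^{(l)}\le3M|\mathcal U|+3X\le12X .$$

(iv) On each lifted arc, bound the weight by its maximum and the energy by $M|B|+X_B$. The total is at most $C_c(m+X)\le3C_cK$. ∎

### 10.2 Proof of the fluctuation bounds (Lemma 3)

Split the sum defining $\bar\xi_j$ according to $i$ modulo $3$. Each part is a sum of independent centred variables with uniformly bounded exponential moments. Bernstein's inequality gives
$$\nu_t(|\bar\xi_j|>s)\le6\exp\{-cls^2\},\qquad0\le s\le1.$$
Put $Y_j=\min\{\bar\xi_j^2,1\}$. Then $\langle\exp\{9c'lY_j\}\rangle\le C$ for some $c'>0$.

Colour $\mathbb T^n$ with $9l$ colours so that distinct sites of the same colour are more than $4l+2$ apart. The $Y_j$ of one colour are independent. Hölder's inequality gives
$$\log\Big\langle\exp\Big\{c'\sum_jY_j\Big\}\Big\rangle\le\frac1{9l}\sum_j\log\langle\exp\{9c'lY_j\}\rangle\le C\,\frac nl .$$
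So $\sum_jY_j$ is tame by the entropy inequality.

By (6.1), $\bar\xi_j$ and $\bar\eta_j$ are bounded for $j\notin\mathcal B$, and $|\bar\xi_j\bar\eta_j|\le Ce_j^{(l)}$ for every $j$. Lemma 2(iii) now gives
$$\sum_j|\bar\xi_j\bar\eta_j|\le C\sum_j\big(\min\{\bar\xi_j^2,1\}+\min\{\bar\eta_j^2,1\}\big)+CX,$$
and the right side is tame. ∎

### 10.3 Proof of the exchange bound (Lemma 4)

By antisymmetry and the Cauchy–Schwarz inequality,
$$|\mathbf E_\psi Z_k|=\frac12\Big|\int Z_k\nabla_k\psi\,d\omega\Big|\le\Big(\int\big(\nabla_k\sqrt\psi\big)^2d\omega\Big)^{1/2}\big(\mathbf E_\psi Z_k^2\big)^{1/2}.$$
Hence
$$\Big|\mathbf E_\psi\sum_kZ_k\Big|\le\frac{n\gamma}{\Lambda^2}D(\psi)+\frac{\Lambda^2}{n\gamma}\mathbf E_\psi\sum_kZ_k^2\le\frac{n\gamma}{\Lambda^2}D(\psi)+\mathbf E_\psi Y+\Lambda^{-2}\mathbf E_\psi\Theta .$$
The right side is at most $C\mathcal R$. ∎

### 10.4 Proof of the block replacement (Lemma 5)

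First we truncate. Let $z_j=p_{j-1}^2/2+V(r_j)+V(r_{j+1})$. Since $\xi_j$ depends only on the variables appearing in $z_j$, we have $|\xi_j|\le Cz_j^{1-d/2}$. Put $\chi(p)=p^d\mathbf 1\{|p|\le2\Lambda\}$ and
$$\xi_j^\circ=\xi_j\mathbf 1\{z_j\le6\Lambda^2\}-\big\langle\xi_j\mathbf 1\{z_j\le6\Lambda^2\}\big\rangle,\qquad\eta_j=\chi(p_j)-\langle\chi(p_j)\rangle .$$
These are centred families of orders $1-d/2$ and $d/2$, and $|\xi_j^\circ|\le C\Lambda$.

Truncation changes the means by $O(\exp\{-c\Lambda^2\})$. It changes the variables themselves only if one of $e_{j-1},e_j,e_{j+1}$ exceeds $2\Lambda^2$. In that case both the original and the truncated product are bounded by a constant times the largest of these energies. So, by (4.4),
$$\sum_j\xi_j(p_j^d-\langle p_j^d\rangle)=\sum_j\xi_j^\circ\eta_j+O(1+X).$$

By (6.2),
$$\sum_j\xi_j^\circ\eta_j=\sum_j\xi^\circ_j\sum_{i\ge0}\lambda_i\eta_{j+i}-l\sum_k\bar\xi_k(\eta_{k+1}-\eta_k),\qquad\bar\xi_k=\frac1l\sum_{i\ge0}\sigma_i\xi^\circ_{k-i}.$$
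The first sum on the right is tame by (6.3) and Lemma 3.

For the second, differentiation of the Gaussian density in its parameters shows that $\langle\chi(p_{k+1})\rangle-\langle\chi(p_k)\rangle=O(1/n)$. So, up to sign and an error $O(l\Lambda)$, that sum equals $\sum_kZ_k$ with
$$Z_k=l\,\bar\xi_k\big(\chi(p_{k+1})-\chi(p_k)\big).$$
The average $\bar\xi_k$ involves neither $p_k$ nor $p_{k+1}$, so $Z_k(\omega^k)=-Z_k(\omega)$. Since $|\bar\xi_k|\le C\Lambda$ and $|\chi|\le4\Lambda^2$,
$$\sum_kZ_k^2\le Cl^2\Lambda^6\sum_k\min\{\bar\xi_k^2,1\}.$$
Now (4.1) and Lemmas 3 and 4 show that $\sum_kZ_k$ is tame. ∎

## 11 Appendix: proof of Lemma 6

The equation for $\varphi$ is Stein's equation for the law of $r$. Put $Y(r)=\beta(V(r)-\tau r)$. Since $\langle g\rangle=0$, we may define
$$\varphi(r)=\beta\int_{-\infty}^rg(s)\exp\{Y(r)-Y(s)\}\,ds=-\beta\int_r^\infty g(s)\exp\{Y(r)-Y(s)\}\,ds .$$
Then $\varphi'-Y'\varphi=\beta g$, which is the required equation.

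The bounds are clear for $r$ in a compact set. We treat large positive $r$ using the second formula. Large negative $r$ are treated in the same way using the first. By (A), for $s\ge r$ and uniformly in $(t,x)$,
$$Y(s)-Y(r)\ge c(s^q-r^q),\qquad|\partial_t(Y(s)-Y(r))|\le C(s^q-r^q),\qquad|g(s)|+|\partial_tg(s)|\le Cs^q.$$
Hence
$$|\varphi(r)|+|\partial_t\varphi(r)|\le C\int_r^\infty s^q\exp\{-c(s^q-r^q)/2\}\,ds\le Cr .$$
An integration by parts gives
$$\varphi'(r)=-\beta Y'(r)\int_r^\infty(g/Y')'(s)\exp\{Y(r)-Y(s)\}\,ds .$$
By (A), the function $(g/Y')'$ is bounded for large $s$. So the integral is $O(r^{1-q})$, and $|\varphi'|\le C$.

Finally, the equation implies $\langle gy\rangle=-\beta^{-1}\langle\varphi y'\rangle$ for $y=r$ and for $y=V$. The choice $y=r$, with (4.10), gives $\langle\varphi\rangle=0$. The choice $y=V$, with (2.3), then gives
$$\langle gV\rangle=-\beta^{-1}\langle\varphi\,(V'-\tau)\rangle=-\beta^{-2}\langle\varphi'\rangle .$$
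By (4.10), $\langle\varphi'\rangle=\partial_t\beta/2$. ∎
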